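# Finite-time blow-up for the two-dimensional compressible Navier–Stokes–Fourier equations of a van der Waals gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the full compressible Navier–Stokes equations in the plane whose velocity, temperature and pressure become infinite in finite time. The gas obeys the van der Waals law with any positive covolume, and its adiabatic exponent lies in $[9/7,2)$. The viscosities and the heat conductivity may be constant. There is no forcing and no vacuum, and the data are constant outside a small disc. To our knowledge this is the first singularity formed from smooth non-vacuum data in a planar viscous compressible flow. It also shows that the large-data global regularity theorems of Lei and Song for the ideal gas fail for every positive covolume.

## 1. Introduction

We consider, on $\mathbb R^2$,

$$
\begin{aligned}
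&\rho_t+\operatorname{div}(\rho u)=0,\\
&\rho(u_t+u\cdot\nabla u)+\nabla p=\operatorname{div}\mathbb S,\\
&c_v\rho(\theta_t+u\cdot\nabla\theta)+\theta p_\theta\operatorname{div}u=\operatorname{div}(\kappa\nabla\theta)+\mathbb S:\nabla u,
\end{aligned}\tag{1.1}
$$

where $\mathbb S=\mu(\nabla u+\nabla u^\top)+\lambda(\operatorname{div}u)I$ and

$$
p=\frac{\rho\theta}{1-b\rho}-a\rho^2,\qquad \gamma=1+\frac1{c_v}.\tag{1.2}
$$

The ideal gas is the case $a=b=0$. For $b>0$ we have $p_\rho>0$ above the critical temperature $\theta_c=8a/(27b)$. Our solutions stay in this range, so phase transitions play no role.

### 1.1 Known results

Whether large smooth planar flows remain smooth is a long-standing question, even in radial symmetry [9].

The positive results need a bulk viscosity that grows with the density. For barotropic flow with constant $\mu$ and $\lambda=\rho^m$, global regularity was proved for $m>3$ by Vaigant and Kazhikhov [17] and for $m>4/3$ by Huang and Li [8]. The range $m\ge1$ was reached in [4, 5, 14]. Lei and Song [12, 13] proved global regularity for the full system (1.1) with $a=b=0$ and $\kappa=\kappa_0\theta^\omega$. Their results cover all $m>1$ and $\omega>0$, as well as slightly sublinear $\lambda$ when $\omega\ge1$.

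The negative results need vacuum, as in Xin [18], or three dimensions. Merle, Raphaël, Rodnianski and Szeftel [15] constructed implosions for the three-dimensional barotropic equations; see also [1, 2, 16]. Gu and Huang [6] extended this to the three-dimensional full system. These constructions perturb a self-similar implosion of the isentropic Euler equations. The corresponding planar implosions are too weak to dominate a constant viscosity.

### 1.2 New results

For $1<\gamma<2$ put

$$
\beta_*=\sqrt{\frac{\gamma-1}{2\gamma}}<\frac12,\qquad
\omega_*=\frac{(1-2\beta_*)(1+\beta_*)}{2\beta_*^2}>0 .
$$

We assume the following about the transport coefficients.

**(H)** The functions $\mu,\lambda,\kappa$ are smooth in $(\rho,\theta)\in(0,1/b)\times(0,\infty)$, with $\mu>0$, $\mu+\lambda\ge0$ and $\kappa>0$. For some $\omega\in[0,\omega_*)$, each $f\in\{\mu,2\mu+\lambda,\kappa\}$ satisfies

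$$
f\le C\theta^\omega,\qquad |\partial_\rho^i(\theta\partial_\theta)^jf|\le C_{ij}f\qquad\text{for }\rho\ge \tfrac1{2b},\ \theta\ge1,\ i,j\ge0 .
$$

Constant coefficients with these signs satisfy (H). We call a solution *radial* if its scalar components depend only on $|x|$ and its velocity is a multiple of $x$ by a function of $|x|$.

**Theorem 1.** Let $b>0$, $a\ge0$ and $9/7\le\gamma<2$, and assume (H). Let $0<\rho_\infty<1/b$, $\theta_\infty>\theta_c$ and $r_0>0$. There are $\beta\in(\beta_*,1/2)$, $T>0$ and a $C^\infty$ radial solution of (1.1)–(1.2) on $[-T,0)\times\mathbb R^2$ with the following properties. Write

$$
\alpha=\frac{2(1-\beta)}{\gamma+1},\qquad s=\frac1\rho-b .
$$

1. At $t=-T$ the solution equals $(\rho_\infty,0,\theta_\infty)$ for $|x|\ge r_0$. At each $t<0$ it differs from this constant by a Schwartz function.
2. On $[-T,0)\times\mathbb R^2$ we have $\inf\rho>0$, $\rho<1/b$ and $\inf\theta>\theta_c$.
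3. There are smooth profiles $S>0$, $\Theta>0$ and $U\not\equiv0$ such that, as $t\uparrow0$,
$$
\big(|t|^{-\alpha}s,\ |t|^{(\gamma-1)\alpha/2}u,\ |t|^{(\gamma-1)\alpha}\theta\big)(t,|t|^\beta\xi)\to(S,U,\Theta)(\xi)\quad\text{in }C^2_{\rm loc}.
$$
In particular $\|u(t)\|_\infty$, $\theta(t,0)$ and $p(t,0)$ tend to infinity.
4. $\|\nabla u(t)\|_\infty\le C|t|^{\alpha-1}$.

**Theorem 2.** Let $b>0$ and $9/7\le\gamma<2$. Consider the first two equations of (1.1) with $p=h(\rho)(1-b\rho)^{-\gamma}$. Assume that $h,\mu,\lambda$ are smooth functions of $\rho\in(0,1/b]$ with $h>0$, $p'>0$, $\mu>0$ and $\mu+\lambda\ge0$. Then the conclusions of Theorem 1 concerning $\rho$, $u$ and $p$ hold.

Theorem 1 has the following consequences.

* It gives blow-up with constant coefficients for $\gamma=5/3$, $7/5$ and $4/3$. Since $\omega_*>1.17$ at $\gamma=7/5$, it also covers a diatomic gas with Sutherland's law, for which $\omega=1/2$.
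* The coefficients $\mu=\text{const}$, $\lambda=\rho^m$, $\kappa=\kappa_0\theta^\omega$ with $m>1$ and $0<\omega<\omega_*$ satisfy (H). With these coefficients and a non-vacuum far field, solutions are global when $a=b=0$ [12]. They can blow up for every $b>0$.
* The integral $\int_{-T}^0\|\nabla u\|_\infty\,dt$ is finite. So the continuation criterion of Beale–Kato–Majda type known for the ideal gas [10] has no analogue here.

The ideal gas with constant coefficients remains open. We do not claim that the blow-up is stable, since the data are selected from a finite-dimensional family. The restriction $\gamma\ge9/7$ enters through Lemmas 4 and 5.

### 1.3 The mechanism

Replacing $\rho$ by $b\rho$, we assume from now on that $b=1$. This changes $a$ and the transport coefficients by constant factors. When the free volume $s$ is small, isentropic flow is approximately governed by

$$
s_t=\operatorname{div}u,\qquad u_t+\nabla s^{-\gamma}=0.\tag{1.3}
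$$

In this regime the sound speed is much larger than the fluid velocity. We construct smooth focusing solutions of (1.3) with length scale $|t|^\beta$, where $\beta<1/2$. This scale is much larger than the diffusive scale $|t|^{1/2}$, so viscosity and heat conduction are perturbations.

The overall strategy comes from [15] and [1]: shoot between two resonances at a sonic point, then remove finitely many unstable modes by Brouwer's theorem. Weighted high-order energies of the kind used below appear in [2, 3]. The new ingredients are the regime (1.3) and the construction of its profiles. That construction rests on the positivity of all higher derivatives of a separatrix, and it needs no computer assistance.

## 2. The self-similar profile

For $t<0$ put $\xi=x/|t|^\beta$, $r=|\xi|$ and $\langle\xi\rangle=(1+r^2)^{1/2}$. With $\alpha$ as in Theorem 1, we look for solutions of (1.3) of the form

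$$
s^0=|t|^\alpha S(\xi),\qquad u^0=|t|^{\alpha+\beta-1}U(\xi).\tag{2.1}
$$

Note that $\alpha+\beta-1=-(\gamma-1)\alpha/2$. The sound speed of the profile is $\mathsf c=\sqrt\gamma\,S^{-(\gamma+1)/2}$.

**Proposition 3.** Let $9/7\le\gamma<2$. For a sequence of exponents $\beta\downarrow\beta_*$ there are smooth radial $S>0$ and $U\not\equiv0$ such that (2.1) solves (1.3) and

$$
r\,\partial_r\mathsf c<\mathsf c\quad\text{on }\mathbb R^2,\tag{2.2}
$$

$$
S\asymp\langle\xi\rangle^{\alpha/\beta},\qquad
\langle\xi\rangle|\nabla^{j+1}\log S|+\big|\nabla^j\big(S^{(\gamma-1)/2}U\big)\big|\le C_j\langle\xi\rangle^{-j}\quad(j\ge0).\tag{2.3}
$$

The auxiliary notation in the proof is local to this section. Throughout, $\beta>\beta_*$ is close to $\beta_*$. At $\beta=\beta_*$ we have

$$
\alpha=\frac{1-2\beta_*^2}{1+\beta_*},\qquad \gamma\alpha=\frac1{1+\beta_*}<1.\tag{2.4}
$$

We use the Briot–Bouquet theorem [7]. Suppose that $\mathcal F$ is analytic, $\mathcal F(0,y_0)=0$, and $\mathcal F_y(0,y_0)$ is not a positive integer. Then $v\,dy/dv=\mathcal F(v,y)$ has a unique analytic solution with $y(0)=y_0$, and this solution depends analytically on parameters.

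### 2.1 Reduction to a scalar equation

Put $D=r\partial_r$, $U=-\xi SV$, $L=D\log S$ and $Z=\mathsf c^2/(\beta r)^2$. Then (1.3) becomes

$$
DV+VL+\beta L=\alpha-2V,\qquad \beta(DV+VL)+\beta^2ZL=(\alpha-1)V .
$$

Given the first equation, the second is equivalent to

$$
(1-\gamma\alpha)V=\alpha\beta+\beta^2(Z-1)L.\tag{2.5}
$$

Since $DZ=-Z(2+(\gamma+1)L)$, substituting (2.5) turns the first equation into

$$
(Z-1)DL=\gamma(Z-1)L^2+(\gamma+1)L^2+\frac{1-2\alpha}\beta L-\frac{\alpha(1-\alpha)}{\beta^2}.
$$

Now set

$$
w=1-\frac1Z,\qquad \hat w=\frac w{1-w},\qquad k=1+\frac{\gamma+1}2L=1-\frac{D\mathsf c}{\mathsf c}.
$$

Writing $'=d/dw$, we obtain

$$
Dw=-2k(1-w),\tag{2.6}
$$

$$
wkk'=-A+Bk-k^2-g\hat w(1-k)^2,\tag{2.7}
$$

where

$$
g=\frac\gamma{\gamma+1},\qquad A=g\Big(1-\frac{\beta_*^2}{\beta^2}\Big),\qquad B=2-\frac{1-2\alpha}{2\beta}.
$$

The centre is $w=1$, the sonic point is $w=0$, and spatial infinity is $w=-\infty$. We need a positive analytic solution of (2.7) on $(-\infty,1]$. In terms of $K=wk$, the equation is

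$$
KK'=F(w,K):=BK-Aw-g\frac{(w-K)^2}{1-w}.\tag{2.8}
$$

At $\beta=\beta_*$ we have $A=0$ and $B=B_*:=\frac1{2\beta_*}+\frac1{1+\beta_*}$. Since $1/3\le\beta_*<1/2$,

$$
\tfrac9{16}\le g<\tfrac23,\qquad \tfrac53<B_*\le\tfrac94 .\tag{2.9}
$$

Let $\epsilon>0$ be the smaller root of $\epsilon^2-B\epsilon+A=0$, and put

$$
n=\frac B\epsilon-1=\frac A{\epsilon^2}.
$$

As $\beta\downarrow\beta_*$, $\epsilon$ tends to $0$ and $n$ increases continuously to $\infty$. If $n$ is not an integer, the Briot–Bouquet theorem gives an analytic solution $k^{\rm an}$ of (2.7) near $0$ with $k^{\rm an}(0)=\epsilon$. Put $K^{\rm an}=wk^{\rm an}$.

For any two nonzero values $K=wk$ and $\tilde K=w\tilde k$,

$$
\frac{F(w,K)}K-\frac{F(w,\tilde K)}{\tilde K}=\frac{K-\tilde K}w\Big[\frac{A+g\hat w}{k\tilde k}-g\hat w\Big].\tag{2.10}
$$

The bracket tends to $n$ as $w\to0$ and $k,\tilde k\to\epsilon$.

### 2.2 Positivity of Taylor coefficients

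For an analytic solution $K$ of (2.8), define

$$
K_j(w)=\frac{(1-w)^{j-1}}{j!}K^{(j)}(w),
$$

$$
\sigma_0=\hat w-K_0,\qquad \sigma_1=\sigma_0+1-K_1,\qquad \sigma_i=\sigma_{i-1}-K_i\quad(i\ge2).
$$

The series $\mathcal K(h)=\sum K_jh^j=K(w+(1-w)h)/(1-w)$ satisfies

$$
\mathcal K\mathcal K_h=B\mathcal K-A(\hat w+h)-g\frac{(\hat w+h-\mathcal K)^2}{1-h}.
$$

Let $j\ge2$ and $i=\lfloor j/2\rfloor$. The coefficient of $h^j$ in the last fraction is $\sigma_i^2-2\sum_{i<l\le j}K_l\sigma_{j-l}$. Also $(1-w)K_j'=(j+1)K_{j+1}-(j-1)K_j$. Comparing coefficients gives

$$
d_jK_j-KK_j'=R_j,\qquad d_j=B-(j+1)K_1+2g\sigma_0-(j-1)K_0,\tag{2.11}
$$

where

$$
R_j=\sum_{l=2}^{i}K_{j+1-l}\big[(j+1)K_l-2g\sigma_{l-1}\big]+Q_j,\tag{2.12}
$$

$$
Q_{2i}=g\sigma_i^2,\qquad
Q_{2i+1}=(i+1)K_{i+1}^2-2gK_{i+1}\sigma_i+g\sigma_i^2\ \ge\ g\Big(1-\frac g{i+1}\Big)\sigma_i^2 .
$$

Thus $R_j$ is a polynomial in $\sigma_1,K_2,\dots,K_{j-1}$. We first treat the limiting case $\epsilon=0$, $w=0$.

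**Lemma 4.** Define $K_j^*$ recursively by $\sigma_1=1$ and $B_*K_j^*=R_j$ for $j\ge2$. Then $K_j^*\ge g/6$ for all $j\ge2$.

*Proof.* We drop the stars on $K_j$. By (2.9),

$$
K_2=\frac g{B_*}\ge\frac{4g}9\ge\frac14,\qquad K_3\ge\Big(1-\frac g2\Big)K_2\ge\frac{8g}{27}.
$$

Let $j\ge4$, and assume the claim for smaller indices. In (2.12) we have $j+1\ge2l+1$. Every bracket there is nonnegative, because $5K_2>2g$, $7K_3>2g$, and $9K_l\ge3g/2\ge2g\sigma_2$ for $l\ge4$. The sum of the brackets is

$$
\mathcal T=(j+1)(1-\sigma_i)-2g-2g\sum_{l=2}^{i-1}\sigma_l .
$$

We have $K_2+K_3+gK_2\ge(2+g/2)K_2\ge g$. Hence, for $2\le l\le i-1$,

$$
g\sigma_l\le g(1-K_2)\le K_2+K_3\le1-\sigma_i .
$$

So $\mathcal T\ge5(1-\sigma_i)-\frac43$ for even $j$, and $\mathcal T\ge6(1-\sigma_i)-\frac43$ for odd $j$. Since $R_j\ge g\mathcal T/6+Q_j$, minimizing over $\sigma_i$ gives

$$
\frac{R_j}g\ge\frac{11}{18}-\frac56\sigma_i+\sigma_i^2\ge\frac7{16}\quad(j\text{ even}),\qquad
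\frac{R_j}g\ge\frac79-\sigma_i+\frac79\sigma_i^2\ge\frac{115}{252}>\frac7{16}\quad(j\text{ odd}).
$$

Therefore $K_j\ge\frac49\cdot\frac7{16}g>g/6$. ∎

The next lemma reduces the perturbation to finitely many coefficients.

**Lemma 5.** Suppose that $\sigma_1\le2$ and $K_l\ge g/7$ for $2\le l\le28$. If $j>28$ and $K_l>0$ for $2\le l<j$, then $R_j>0$.

*Proof.* For $l\le28$ the bracket in (2.12) is at least $30g/7-4g>0$. For $l>28$ it is positive because $\sigma_{l-1}\le\sigma_{28}\le2-27g/7<0$. Finally $Q_j\ge0$. ∎

For the formal series $K=\epsilon w+\sum_{j\ge2}K_j(0)w^j$, equation (2.11) reads

$$
\epsilon(n-j)K_j(0)=R_j(0).\tag{2.13}
$$

For fixed $j$ we have $K_j(0)\to K_j^*$ as $\epsilon\to0$. By Lemmas 4 and 5 and induction, for all small $\epsilon$,

$$
K_j(0)>0\quad(2\le j<n),\qquad R_j(0)>0\quad(2\le j<n+1).\tag{2.14}
$$

### 2.3 From the centre through the sonic point

Put $v=1-w$ and $k=1-vy$. Then (2.7) becomes $v\,dy/dv=y_0-y+v\,\mathcal G(v,y)$, with $\mathcal G$ analytic and $y_0=(1-\epsilon)(B-\epsilon-1)>0$. So there is a solution $k^{\rm in}=1-y_0v+O(v^2)$ that is analytic at $w=1$ and continuous in $\beta$.

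For $0<w<1$, equation (2.7) gives $k'>0$ at $k=1$ and $k'<0$ at $k=\epsilon$. Hence $k^{\rm in}$ extends to $(0,1)$, with $\epsilon<k^{\rm in}<1$. The function $z=k^{\rm in}-\epsilon$ satisfies

$$
wz'\ge\frac{B-\epsilon-k^{\rm in}}{k^{\rm in}}\,z-Cw\qquad(0<w\le1/2).
$$

The coefficient of $z$ is at least $1/2$, so $z=O(w^{1/2})$. The coefficient therefore tends to $n-1>2$, and a second integration gives

$$
k^{\rm in}=\epsilon+O(w),\tag{2.15}
$$

locally uniformly in $\beta>\beta_*$.

**Lemma 6.** For every large integer $N$ there is a $\beta$ with $N<n<N+1$ such that $k^{\rm in}=k^{\rm an}$ for small $w>0$.

*Proof.* Let $M\in\{N,N+1\}$ and $\delta=n-M$. We work on three compact parameter sets:

* (I) $M=N$ and $0\le\delta\le1/4$;
* (II) $M=N+1$ and $-1/4\le\delta\le0$;
* (III) $M=N$ and $\delta$ in a compact subset of $(0,1)$.

On each set, the polynomial $P=\epsilon w+\sum_{2\le j<M}K_j(0)w^j$ and the number $\varrho=R_M(0)/\epsilon$ are continuous in $\beta$. By (2.14), $\varrho>0$. Moreover

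$$
F(w,P)/P-P'=-\varrho w^{M-1}+O(w^M).
$$

Put $K^{\rm in}=wk^{\rm in}$ and $h=(K^{\rm in}-P)/w^M$. By (2.10) and (2.15),

$$
wh'=(\delta+O(w))h-\varrho+O(w)\qquad(0<w\le w_0),
$$

with $w_0$ and the constants uniform on each set. Integrating down from $w_0$ gives $|h|\le Cw^{-1/4}$ on (I) and (II), and $|h|\le C$ on (III). For $\delta\ne0$,

$$
\big(w^{-\delta}(h-\varrho/\delta)\big)'=w^{-\delta}O(1+|h|),
$$

and on each set the right side has a uniform integrable majorant. Since $K_M(0)=\varrho/\delta$, the limit

$$
\Lambda(\beta)=\lim_{w\downarrow0}w^{-n}(K^{\rm in}-K^{\rm an})=\lim_{w\downarrow0}w^{-\delta}(h-\varrho/\delta)
$$

exists. By (III) it is continuous for $N<n<N+1$. On (I) and (II) we have $\Lambda=-w_0^{-\delta}\varrho/\delta+O(1)$. Thus $\Lambda\to-\infty$ as $n\downarrow N$, and $\Lambda\to+\infty$ as $n\uparrow N+1$.

Choose a zero of $\Lambda$. By (2.10), the difference $E=K^{\rm in}-K^{\rm an}$ solves $wE'=(n+O(w))E$. Hence $w^{-n}E\to0$ forces $E\equiv0$. ∎

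### 2.4 From the sonic point to infinity

**Lemma 7.** If $N$ is large and odd and $N<n<N+1$, then $k^{\rm an}$ extends to a positive solution of (2.7) on $(-\infty,0]$.

*Proof.* **Step 1: a separatrix.** The planar system $\dot w=K$, $\dot K=F(w,K)$ has the equilibrium $(w_s,0)$, where $w_s=-A/(g-A)$. At this point $F_w=A-A^2/g>0$ and $F_K=B-2A$, so it is a saddle. Its stable manifold is an analytic graph $K^s(w)$ whose slope at $w_s$ is negative and $O(\epsilon)$.

On $(w_s,0)$ we have $F(w,0)>0$. Since $(K^2)'=2F$, the function $K^s$ cannot return to zero on this interval. Also, (2.7) gives $k'<0$ at $k=\epsilon$. Hence $K^s$ extends to $(w_s,0)$, with

$$
\epsilon w<K^s(w)<0 .
$$

**Step 2: all its derivatives of order at least two are positive.** Along $K^s$, equation (2.11) reads

$$
|K^s|K_j'+d_jK_j=R_j,\qquad K_j(w_s)=R_j(w_s)/d_j(w_s).\tag{2.16}
$$

Here $d_j(w_s)\ge B-2A>0$ for every $j$. The quantity $R_2=g\sigma_1^2$ is nonnegative, and it is positive at $w_s$. So $K_2>0$, and $K^s$ is convex. Convexity gives

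$$
(K^s)'(w_s)\le(K^s)'\le K^s/w<\epsilon .
$$

Thus $K_0,K_1,\sigma_0$ and $\sigma_1-1$ are $O(\epsilon)$ uniformly on $[w_s,0)$.

For fixed $j$ it follows that $d_j\to B_*$ uniformly as $\epsilon\to0$. By (2.16), $K_j$ then lies between the infimum and the supremum of $R_j/d_j$. By induction, $K_j\to K_j^*$ uniformly for each fixed $j$. For small $\epsilon$ we therefore have $\sigma_1\le2$ and $K_l\ge g/7$ for $2\le l\le28$, on all of $[w_s,0)$. Lemma 5 and (2.16) now give, by induction,

$$
(K^s)^{(j)}>0\quad\text{on }[w_s,0),\qquad j\ge2.\tag{2.17}
$$

**Step 3: comparison.** By convexity, $K^s/w$ and $(K^s)'$ have a common limit in $(0,\epsilon]$ as $w\uparrow0$. By (2.8) this limit is $\epsilon$. So, by (2.10), $E=K^s-K^{\rm an}$ satisfies $wE'=(n+o(1))E$, and therefore $E=o(|w|^N)$.

Since $n<N+1$, (2.13) and (2.14) give $(K^{\rm an})^{(N+1)}(0)<0$. With (2.17), this shows that $E^{(N+1)}>0$ for small $w<0$.

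Apply the mean value theorem for divided differences at the points $w,2w,\dots,(j+1)w$. It shows that, for each $j\le N$, $E^{(j)}$ tends to zero along some sequence $w\uparrow0$. As $E^{(N)}$ is increasing, it is negative. Then $E^{(N-1)}$ is decreasing, hence positive, and so on. We arrive at $(-1)^{N+1}E>0$. Since $N$ is odd, $K^{\rm an}<K^s$ for small $w<0$.

**Step 4: continuation.** Solutions of (2.8) cannot become infinite at a finite $w<0$, because $|F/K|\le C|K|$ for $|K|\ge1$ and bounded $w\le0$. By uniqueness, $K^{\rm an}<K^s<0$ on $(w_s,0)$. Since $(K^2)'=2F$ is bounded, $K^{\rm an}$ has a limit at $w_s$. The limit is nonzero, as otherwise $K^{\rm an}$ would lie on the stable manifold. For $w<w_s$ we have $F(w,0)<0$, so $K^{\rm an}$ cannot reach zero as $w$ decreases. ∎

*Proof of Proposition 3.* Take $N$ large and odd, and take $\beta$ from Lemma 6. By Lemmas 6 and 7, equation (2.7) has a positive analytic solution $k$ on $(-\infty,1]$. Define $r(w)$ by (2.6), put $\mathsf c=\beta r\sqrt Z$, and define $V$ by (2.5). Reversing §2.1 gives a solution of (1.3). Inequality (2.2) is the statement $k>0$.

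Near the centre, $Dv=2vk$ with $k=1+O(v)$. So $v$ is an analytic function of $r^2$ with a simple zero. Consequently $\mathsf c^2=\beta^2r^2/v$, $S$, $ZL$ and $V$ are analytic in $r^2$, and $S(0)>0$. The first profile equation gives $V(0)=\alpha/2$, so $U\not\equiv0$.

For $w<0$, equation (2.7) reads

$$
k\,\frac{dk}{d\log|w|}=G(k)-gZ(1-k)^2,\qquad G(k)=g-A+(B-2g)k-(1-g)k^2 .
$$

The concave quadratic $G$ satisfies $G(0)>0$, $G(1/\beta)=0$ and $G'(1/\beta)=-1/(2\beta)$. Since $Z\to0$ as $w\to-\infty$, we get $k\to1/\beta$, and then $r\to\infty$ by (2.6). In the variable $\log r$,

$$
DZ=-2kZ,\qquad Dk=\frac2{1-Z}\big[G(k)-gZ(1-k)^2\big].
$$

The equilibrium $(0,1/\beta)$ of this system has eigenvalues $-2/\beta$ and $-1/\beta$. Hence $Z$ and $k-1/\beta$ are $O(r^{-1/\beta})$, together with all their $D$-derivatives. The same is then true of $L-\alpha/\beta$ and, by (2.5), of $V$. This gives (2.3), because $S^{(\gamma-1)/2}U=-\xi VS^{(\gamma+1)/2}$. ∎

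## 3. The equation for the perturbation

By (2.4), the ratio $(1-2\beta)/((\gamma-1)\alpha)$ equals $\omega_*$ at $\beta=\beta_*$. We can therefore fix a profile from Proposition 3, and a number $\delta>0$, such that

$$
\alpha<1,\qquad 2\delta\le\min\{\alpha,\ 2\beta,\ 1-2\beta-\omega(\gamma-1)\alpha\}.\tag{3.1}
$$

In particular $1/\beta>2$.

Put $q=\log s$, $\vartheta=\log\theta$ and $\nu=2\mu+\lambda$. Radial velocities are curl-free, so (1.1) becomes

$$
\begin{aligned}
q_t+u\cdot\nabla q&=\tfrac{1+s}s\operatorname{div}u,\\
u_t+u\cdot\nabla u&=\tfrac{(1+s)\theta}s\big[(1-\Gamma)\nabla q-\nabla\vartheta\big]\\
&\quad+(1+s)\big[\nu\Delta u+(\nabla u+\nabla u^\top)\nabla\mu+(\operatorname{div}u)\nabla\lambda\big],\\
c_v(\vartheta_t+u\cdot\nabla\vartheta)&=-\tfrac{1+s}s\operatorname{div}u\\
&\quad+(1+s)\big[\kappa\Delta\vartheta+\kappa|\nabla\vartheta|^2+\nabla\kappa\cdot\nabla\vartheta+\theta^{-1}\mathbb S:\nabla u\big].
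\end{aligned}\tag{3.2}
$$

Here $\Gamma=2as^2/(\theta(1+s)^3)\le\theta_c/\theta$. With $\theta^0=(s^0)^{1-\gamma}$, the self-similar solution (2.1) solves the model system

$$
q_t=s^{-1}\operatorname{div}u,\qquad u_t=\tfrac\theta s(\nabla q-\nabla\vartheta),\qquad c_v\vartheta_t=-s^{-1}\operatorname{div}u.\tag{3.3}
$$

Let $\tau=-\log|t|$ and $\ell=|t|^\beta\langle\xi\rangle=(|x|^2+|t|^{2\beta})^{1/2}$. Then $|t|\partial_t=\partial_\tau+\beta\xi\cdot\nabla_\xi$. By (2.3),

$$
s^0\asymp\ell^{\alpha/\beta},\qquad \theta^0\asymp\ell^{-(\gamma-1)\alpha/\beta},\qquad
\frac{|t|\sqrt{\theta^0}}{s^0\ell}\asymp|t|\ell^{-1/\beta}=\langle\xi\rangle^{-1/\beta}.\tag{3.4}
$$

Shrink $r_0$ so that $\theta^0\ge\theta_\infty$ for $|x|\le r_0$ and small $|t|$. Let $0\le\chi(x)\le1$ be a smooth radial cutoff, supported in $|x|\le r_0$ and equal to $1$ for $|x|\le r_0/2$. Define the background and the perturbation by

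$$
(\bar q,\bar u,\bar\vartheta)=\chi\,(q^0,u^0,\vartheta^0)+(1-\chi)(q_\infty,0,\vartheta_\infty),
$$

$$
\Phi=(\Phi_1,\Phi_2,\Phi_3)=\Big(q-\bar q,\ \frac{u-\bar u}{\sqrt{\bar\theta}},\ \sqrt{c_v}\,(\vartheta-\bar\vartheta)\Big).
$$

Since $\bar\theta\ge\theta_\infty>\theta_c$, we can fix $\eta_0\in(0,1)$ such that $\theta-\theta_c$ and $1-\Gamma$ have positive lower bounds whenever $|\Phi|\le\eta_0$.

From now on $\Phi$ is a function of $(\tau,\xi)$, and $\nabla$ means $\nabla_\xi$. Put $\mathcal D^i=\langle\xi\rangle^i\nabla^i=\ell^i\nabla_x^i$. For a coefficient $F(\tau,\xi,\Phi)$, we write $F=\mathcal O(M)$ if

$$
|\mathcal D^i\partial_\Phi^jF|\le C_{ij}M\quad\text{for all }i,j,
$$

uniformly for large $\tau$ and $|\Phi|\le\eta_0$. We use the same notation for coefficients that also depend on a bounded argument $\mathcal D\Phi$.

For $e\in\mathbb R^2$ define

$$
\mathbb A(e)\Phi=\gamma^{-1/2}\big(e\cdot\Phi_2,\ (\Phi_1-c_v^{-1/2}\Phi_3)e,\ -c_v^{-1/2}e\cdot\Phi_2\big).
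$$

This matrix is symmetric and has norm $|e|$.

**Lemma 8.** The perturbation satisfies

$$
\partial_\tau\Phi=\mathcal L\Phi+G\,\mathcal D\Phi+H\Phi+f+\mathcal V,\qquad
\mathcal L=-\beta\xi\cdot\nabla+\mathsf c\,\mathbb A(\nabla)+\mathbb B(\xi),\tag{3.5}
$$

with the following properties.

**(a)** $\mathbb B=\mathcal O(\langle\xi\rangle^{-2})$, and $\mathcal L$ commutes with rotations and reflections.

**(b)** $G,H=\mathcal O(\langle\xi\rangle^{-2}+e^{-\delta\tau})$, and their values at $\Phi=0$ are $\mathcal O(e^{-\delta\tau})$. The source $f(\tau,\xi)$ is $\mathcal O(e^{-2\delta\tau})$ and is supported in $|\xi|\le r_0e^{\beta\tau}$.

**(c)** The uniformly positive matrix $\Sigma=\operatorname{diag}(1-\Gamma,\ (\bar\theta/\theta)I_2,\ 1)=\mathcal O(1)$ symmetrizes the operator $\mathsf c\,\mathbb A(\nabla)+G\mathcal D$. Moreover $\langle\xi\rangle^{-2}\Gamma=\mathcal O(e^{-\delta\tau})$.

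**(d)** $\mathcal V_1=0$ and

$$
\begin{aligned}
\mathcal V_2&=d_2\big[a_2(\Phi)\langle\xi\rangle^2\Delta\Phi_2+F_2(\Phi,\mathcal D\Phi)\big],\\
\mathcal V_3&=d_3\big[a_3(\Phi)\langle\xi\rangle^2\Delta\Phi_3+F_3(\Phi,\mathcal D\Phi)\big]+d_2F_4(\Phi,\mathcal D\Phi_2).
\end{aligned}
$$

Here $a_i,F_i=\mathcal O(1)$ and $\inf a_i>0$. The functions $d_i(\tau,\xi)$ satisfy $|\mathcal D^jd_i|\le C_jd_i$ and $0<d_i\le Ce^{-\delta\tau}\langle\xi\rangle^{-2}$.

*Proof.* By (2.3), the functions $\mathcal D\bar q$, $\mathcal D\bar\vartheta$ and $\bar u/\sqrt{\bar\theta}$ are $\mathcal O(1)$. By (3.3) and (3.4),

$$
|t|\partial_t\bar q,\quad |t|\partial_t\bar\vartheta,\quad \bar\theta^{-1/2}|t|\partial_t\bar u\ =\ \mathcal O(\langle\xi\rangle^{-1/\beta}).\tag{3.6}
$$

First make the substitution in the model (3.3), with $\chi\equiv1$. By self-similarity and (3.4), the result is

$$
|t|\partial_t\Phi=G_0(\xi,\Phi)\mathcal D\Phi+H_0(\xi,\Phi)\Phi,\qquad G_0,H_0=\mathcal O(\langle\xi\rangle^{-1/\beta}).
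$$

There is no source, because the profile is an exact solution. The linear part is $\mathsf c\,\mathbb A(\nabla)+\mathbb B$, with $\mathbb B=H_0(\xi,0)$. This gives (a).

Now compare with the inviscid part of (3.2). On $|x|\le r_0/2$, the differences come from the convective terms, the factor $1+s$, and $\Gamma$. Each carries an extra factor $\mathcal O(\bar s)$. Their coefficients and sources are therefore $\mathcal O(\bar s\langle\xi\rangle^{-1/\beta})$, which is $\mathcal O(|t|^\alpha)$. On $|x|\ge r_0/2$, all inviscid coefficients and sources of both systems are $\mathcal O(|t|)$. The source vanishes for $|x|\ge r_0$. This proves (b).

The symmetry in (c) is read off from (3.2). The bound follows from $\Gamma=\mathcal O(\min(\ell,1)^{\alpha/\beta})$ and (3.1).

For (d), take $d_2=|t|\ell^{-2}\nu(\bar\rho,\bar\theta)$ and $d_3=|t|\ell^{-2}\kappa(\bar\rho,\bar\theta)$. The states under consideration lie in the union of a compact set and the region specified in (H). On these states, all derivatives of positive order of $\log\mu$, $\log\nu$ and $\log\kappa$ with respect to $(q,\vartheta)$ are bounded. Also $\mu\le\nu$. This gives the stated form, with $F_4$ the viscous heating. Finally,

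$$
d_i\le C|t|^{1-2\beta-\omega(\gamma-1)\alpha}\langle\xi\rangle^{-2},
$$

and (3.1) applies. ∎

## 4. The linearized problem

Define

$$
\|\Phi\|_{m,j}^2=\sum_{i\le m}\int|\mathcal D^i\Phi|^2\langle\xi\rangle^{-2-2j}\,d\xi .
$$

Let $X^m_j$ be the completion of the radial $C_c^\infty$ fields in this norm. Applying the Sobolev, interpolation and interior elliptic estimates on the unit disc and on rescaled dyadic annuli gives

$$
\|\langle\xi\rangle^{-j}\mathcal D^i\Phi\|_\infty\le C\|\Phi\|_{i+2,j},\qquad
\|\Phi\|_{m-1,j}\le\varepsilon\|\Phi\|_{m,j}+C_\varepsilon\|\Phi\|_{0,j},\tag{4.1}
$$

$$
\|\Phi\|_{m,j}\asymp\|\Phi\|_{0,j}+\|\langle\xi\rangle^m\Delta^{m/2}\Phi\|_{0,j}\qquad(m\text{ even}).\tag{4.2}
$$

By Rellich's theorem, $X^m_1$ embeds compactly in $X^0_2$ for $m\ge1$.

We need a weight adapted to the sound speed. For a radial function $\varphi$, with $'=\partial_r$, put

$$
\mathcal R[\varphi]=\beta(\varphi-r\varphi')-|\mathsf c'\varphi-\mathsf c\varphi'| .
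$$

Then

$$
\mathcal R[\langle\xi\rangle]=\beta\langle\xi\rangle^{-1}-O(\langle\xi\rangle^{1-1/\beta}),\qquad
\mathcal R[\langle\xi\rangle+M\mathsf c]=\mathcal R[\langle\xi\rangle]+M\beta(\mathsf c-r\mathsf c').
$$

Since $1/\beta>2$, the first quantity exceeds $\beta\langle\xi\rangle^{-1}/2$ outside a compact set. By (2.2), we can fix $M$ so large that $\varphi=\langle\xi\rangle+M\mathsf c$ satisfies

$$
\varphi\asymp\langle\xi\rangle,\qquad \mathcal R[\varphi]/\varphi\ge c_0\langle\xi\rangle^{-2},\qquad 1-r\varphi'/\varphi=O(\langle\xi\rangle^{-2})\tag{4.3}
$$

for some $c_0>0$. For even $m$, (4.2) shows that

$$
(\Phi,\tilde\Phi)_{m,j}=\int\big(\Phi\cdot\tilde\Phi+\varphi^{2m}\Delta^{m/2}\Phi\cdot\Delta^{m/2}\tilde\Phi\big)\langle\xi\rangle^{-2-2j}d\xi
$$

is an equivalent inner product on $X^m_j$.

**Lemma 9.** For every sufficiently large even $m$ there are $c_1,C>0$ such that, for $j\in\{0,1\}$ and every radial Schwartz field $\Phi$,

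$$
(\mathcal L\Phi,\Phi)_{m,j}\le-j\beta(\Phi,\Phi)_{m,j}-c_1\|\Phi\|_{m,j+1}^2+C\|\Phi\|_{0,j+1}^2 .
$$

*Proof.* A radial scalar $\phi$ and a radial vector field $v$ satisfy

$$
(\xi\cdot\nabla)\nabla\phi=\xi\Delta\phi-\nabla\phi,\qquad \xi\cdot\nabla\operatorname{div}v=\xi\cdot\Delta v .
$$

Also $\nabla\mathsf c=(\mathsf c'/r)\xi$, where $\mathsf c'/r=O(\langle\xi\rangle^{-1-1/\beta})$. With $\Psi=\Delta^{m/2}\Phi$, Leibniz' rule therefore gives

$$
\Delta^{m/2}\mathcal L\Phi=\mathcal L\Psi-m\beta\Psi+m\mathbb A(\nabla\mathsf c)\Psi+\mathcal E,\qquad
|\mathcal E|\le C_m\langle\xi\rangle^{-m-2}\sum_{i<m}|\mathcal D^i\Phi| .\tag{4.4}
$$

Multiply by $W\Psi$, where $W=\varphi^{2m}\langle\xi\rangle^{-2-2j}$, and integrate the first-order terms by parts. The terms proportional to $m$ form the matrix

$$
m\big[-\beta(1-r\varphi'/\varphi)+\mathbb A(\nabla\mathsf c-\mathsf c\nabla\varphi/\varphi)\big]\le-m\,\mathcal R[\varphi]/\varphi .
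$$

The rest of the transport term gives $-j\beta+(1+j)\beta\langle\xi\rangle^{-2}$. All other coefficients are $O(\langle\xi\rangle^{-2})$, independently of $m$. Hence

$$
\int W\Psi\cdot\Delta^{m/2}\mathcal L\Phi\le\int W|\Psi|^2\Big[-j\beta-\frac{mc_0-C_0}{\langle\xi\rangle^{2}}\Big]+C_m\|\Phi\|_{m,j+1}\|\Phi\|_{m-1,j+1},
$$

with $C_0$ independent of $m$. The same calculation with $m=0$ bounds the undifferentiated part by $-j\beta\|\Phi\|_{0,j}^2+C_0\|\Phi\|_{0,j+1}^2$. Take $m$ with $mc_0>C_0$, and use (4.1) and (4.2). ∎

Fix an even $m\ge8$ such that Lemma 9 holds for both $m$ and $m-2$. Let $Y=X^{m-2}_1$, with the inner product $(\cdot,\cdot)_{m-2,1}$.

**Lemma 10.** The operator $\mathcal L$ generates a strongly continuous semigroup on $Y$. There are $\zeta\in(0,\delta/2)$, $\zeta'>0$ and a finite-rank projection $P$ commuting with the semigroup such that

$$
\|e^{\tau\mathcal L}(I-P)\|\le Ce^{-(\zeta+\zeta')\tau}.
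$$

Moreover, $PY$ has a Euclidean norm $|\cdot|$ for which $(\mathcal L+\zeta)z\cdot z\ge\zeta'|z|^2$ for all $z\in PY$.

*Proof.* The system $\partial_\tau\Phi=\mathcal L\Phi$ is symmetric hyperbolic, with speeds $O(\langle\xi\rangle)$. So radial $C_c^\infty$ data have global smooth radial solutions with compact support at each time. By Lemma 9 and density, these solutions define a strongly continuous semigroup on $Y$, and

$$
\|e^{\mathcal L}\Phi\|_Y^2\le e^{-2\beta}\|\Phi\|_Y^2+C\int_0^1\|e^{\tau\mathcal L}\Phi\|_{0,2}^2\,d\tau .
$$

Along a weakly null sequence of unit vectors, the integral tends to zero by the compact embedding and dominated convergence. Thus the essential norm of $e^{\mathcal L}$ is at most $e^{-\beta}$. Outside the closed disc of that radius, the spectrum consists of isolated eigenvalues of finite multiplicity.

Choose $0<\zeta<\min(\beta,\delta/2)$ such that no point of the spectrum has modulus $e^{-\zeta}$. Let $P$ be the Riesz projection for the part of the spectrum with larger modulus. The decay estimate follows from the spectral radius formula. On $PY$, all eigenvalues of $\mathcal L+\zeta$ have positive real part. Lyapunov's theorem then gives the norm, after decreasing $\zeta'$. ∎

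## 5. The nonlinear problem

**Lemma 11.** There is a constant $C$ such that the following holds for all small $\eta>0$ and all large $\tau$. Let $\Phi$ be a radial Schwartz solution of (3.5) with $\|\Phi\|_{m,0}\le\eta$. Put $\Psi=\Delta^{m/2}\Phi$ and

$$
E=\int\big(|\Phi|^2+\varphi^{2m}\,\Sigma\Psi\cdot\Psi\big)\langle\xi\rangle^{-2}d\xi\asymp\|\Phi\|_{m,0}^2 .
$$

Then

$$
\|\partial_\tau\Phi-\mathcal L\Phi\|_Y\le C\eta\|\Phi\|_Y+Ce^{-\delta\tau},\tag{5.1}
$$

$$
\frac{dE}{d\tau}\le C\|\Phi\|_Y^2+Ce^{-\delta\tau}.\tag{5.2}
$$

*Proof.* By (4.1), $|\mathcal D^i\Phi|\le C\eta$ for $i\le m-2$. In a product of derivatives of $\Phi$ of total order at most $m+1$, every factor except possibly the highest obeys this bound. By Lemma 8(b),

$$
\|f\|_{m,0}\le C\tau^{1/2}e^{-2\delta\tau}\le Ce^{-\delta\tau}.
$$

*Proof of (5.1).* The term $\mathcal V$ has order two, so $\|\mathcal V\|_Y\le Ce^{-\delta\tau}$.

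Next differentiate $G\mathcal D\Phi+H\Phi$ at most $m-2$ times. By Lemma 8(b), apart from terms of norm $O(e^{-\delta\tau})$, the result is bounded by products of at least two factors $|\mathcal D^i\Phi|$, of total order at most $m-1$. If all orders are at most $m-2$, we estimate the highest factor in $X^0_1$ and the others by $C\eta$. The only remaining product is $|\Phi||\mathcal D^{m-1}\Phi|$. Its weighted norm is at most

$$
\|\langle\xi\rangle^{-1}\Phi\|_\infty\|\Phi\|_{m-1,0}\le C\eta\|\Phi\|_Y .
$$

*Proof of (5.2).* Put

$$
W=\varphi^{2m}\langle\xi\rangle^{-2},\qquad \mathfrak e=\eta\langle\xi\rangle^{-2}+e^{-\delta\tau},\qquad \Xi=\sum_{i\le m}|\mathcal D^i\Phi| .
$$

By (3.5), $|(\partial_\tau+\beta\xi\cdot\nabla)\Phi|\le C\mathfrak e$. Together with (3.6) and Lemma 8(c), this gives, along the solution,

$$
|(\partial_\tau+\beta\xi\cdot\nabla)\Sigma|+\langle\xi\rangle^{-2}|\Sigma-I|\le C\mathfrak e .\tag{5.3}
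$$

By Lemma 8(b,c),

$$
\Sigma\big(\mathsf c\,\mathbb A(\nabla)+G\mathcal D\big)=\mathsf c\,\mathbb A(\nabla)+\tilde G\mathcal D,
$$

where the coefficient matrices of $\tilde G$ are symmetric and $|\tilde G|+|\mathcal D\tilde G|\le C\mathfrak e$ along the solution. The product bound above gives

$$
\big|\Delta^{m/2}(G\mathcal D\Phi+H\Phi)-G\mathcal D\Psi\big|\le C\mathfrak e\langle\xi\rangle^{-m}\Xi .
$$

Differentiate $E$, use (4.4), and integrate all inviscid first-order terms by parts. By (4.3), the coefficient $\frac\beta{2W}\operatorname{div}(\xi W)-m\beta$ is $O(\langle\xi\rangle^{-2})$. So are $\mathbb A(\nabla\mathsf c)$ and $\mathbb B$, and $\mathcal E$ carries the same factor. By (5.3), replacing $\Sigma$ by $I$ in these terms therefore produces errors with coefficient $O(\mathfrak e)$. Thus the inviscid terms contribute to $\frac12\,dE/d\tau$ at most

$$
(\mathcal L\Phi,\Phi)_{m,0}+C\int\mathfrak e\,\Xi^2\langle\xi\rangle^{-2}+C\|f\|_{m,0}
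\le(\mathcal L\Phi,\Phi)_{m,0}+C\eta\|\Phi\|_{m,1}^2+Ce^{-\delta\tau}.\tag{5.4}
$$

It remains to treat $\mathcal V$. For $i=2,3$ put $X_i=\langle\xi\rangle^{m+1}|\nabla\Psi_i|$, and let $\mathcal V_i^\circ$ be $\mathcal V_i$ without the term $d_2F_4$. By Lemma 8(d),

$$
\nabla\Delta^{m/2-1}\mathcal V_i^\circ=d_ia_i\langle\xi\rangle^2\nabla\Psi_i+O\big(d_i\langle\xi\rangle^{1-m}(1+\Xi)\big).
$$

The only derivatives of order $m+1$ in $\Delta^{m/2}F_4$ occur in the combination $\nabla\Psi_2$. Hence

$$
|\Delta^{m/2}(d_2F_4)|\le Cd_2\langle\xi\rangle^{-m}(1+\Xi+X_2).
$$

Integrate by parts once in the terms containing $\mathcal V_i^\circ$. Since $\Sigma$ is diagonal and uniformly positive, the total contribution of $\mathcal V$ is, for some $c_2>0$, at most

$$
\sum_{i=2,3}\int d_i\big[-c_2X_i^2+C(1+\Xi)X_i+C(1+\Xi)^2\big]\langle\xi\rangle^{-2}
\le Ce^{-\delta\tau}\int(1+\Xi)^2\langle\xi\rangle^{-4}\le Ce^{-\delta\tau}.
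$$

Finally, apply Lemma 9 with $j=0$ in (5.4). For small $\eta$ it absorbs $C\eta\|\Phi\|_{m,1}^2$, and it leaves $C\|\Phi\|_{0,1}^2\le C\|\Phi\|_Y^2$. ∎

### Proof of Theorem 1

We use the classical local theory of symmetric hyperbolic–parabolic systems [11]. Smooth data that are constant outside a compact set have a unique maximal solution whose difference from the constant lies in every $H^j$. It depends continuously on the data, and it is radial if the data are. It continues as long as $(q,u,\vartheta)$ stays bounded in $W^{4,\infty}$.

The difference from the constant solves a linear homogeneous hyperbolic–parabolic system with smooth bounded coefficients. Energy estimates with the weights $\langle x\rangle^j\langle\varepsilon x\rangle^{-j}$, as $\varepsilon\to0$, show that it is a Schwartz function. These bounds are locally uniform in the data, so continuous dependence also holds in our weighted norms.

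**Choice of data.** Radial $C_c^\infty$ fields are dense in $Y$, and $P$ has finite rank. So there is a linear map $J$ from $PY$ into such fields with $PJ=I$. For $z\in PY$ with $|z|\le1$, solve (1.1) with

$$
\Phi(\tau_0)=e^{-\zeta\tau_0}Jz,\qquad T=e^{-\tau_0}.
$$

For large $\tau_0$ these data are constant on $|x|\ge r_0$. Put $\mathcal Z(\tau)=e^{\zeta\tau}P\Phi(\tau)$, so that $\mathcal Z(\tau_0)=z$.

**A priori bounds.** Suppose that $|\mathcal Z|\le1$ and $\|\Phi\|_{m,0}\le\eta$ on $[\tau_0,\tau_1]$. Let $\mathcal M=\sup_{[\tau_0,\tau_1]}e^{\zeta\tau}\|\Phi\|_Y$. Duhamel's formula for $(I-P)\Phi$, Lemma 10 and (5.1) give $\mathcal M\le C+C\eta\mathcal M$. So, for small $\eta$,

$$
\|\Phi(\tau)\|_Y\le C_1e^{-\zeta\tau},\tag{5.5}
$$

where $C_1$ is independent of $\eta,\tau_0,\tau_1$ and $z$. Integrating (5.2), and using $2\zeta<\delta$, we obtain

$$
\|\Phi(\tau)\|_{m,0}\le Ce^{-\zeta\tau_0}.\tag{5.6}
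$$

At any time in this interval at which $|\mathcal Z|=1$, Lemma 10 and (5.1) give

$$
\frac12\frac d{d\tau}|\mathcal Z|^2\ge\zeta'-CC_1\eta-Ce^{-(\delta-\zeta)\tau_0}.\tag{5.7}
$$

Fix $\eta$ small, and then $\tau_0$ large, so that the right side of (5.7) is positive and the right side of (5.6) is less than $\eta/2$. By continuity and the continuation criterion, the solution exists and satisfies (5.5) and (5.6) for as long as $|\mathcal Z|\le1$.

**Selection of $z$.** If $PY=\{0\}$, there is nothing to select. Otherwise, suppose that for every $z$ in the closed unit ball the curve $\mathcal Z$ reaches the unit sphere at a finite first time $\tau_*(z)\ge\tau_0$. By (5.7) the crossing is transversal, so $\tau_*$ is continuous. Then $z\mapsto\mathcal Z(\tau_*(z))$ is a continuous retraction of the ball onto its boundary, which contradicts Brouwer's theorem. Hence for some $z$ the solution exists for all $\tau\ge\tau_0$ and satisfies (5.5) and (5.6).

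**Conclusion.** Statement 1 holds by construction. By (5.6) and (4.1), $|\Phi|\le\eta_0$, which gives statement 2. By (5.5), $\Phi\to0$ in $C^2_{\rm loc}$, which gives statement 3 with $\Theta=S^{1-\gamma}$. Finally,

$$
|\nabla_xu|\le C\sqrt{\bar\theta}/\ell\le C|t|^{\alpha-1},
$$

which is statement 4. ∎

### Proof of Theorem 2

Rescale time and velocity so that $s^\gamma p\to1$ as $s\to0$. Define $\theta=s^{1-\gamma}$ and $1-\Gamma=-\gamma^{-1}s^{\gamma+1}\,dp/ds$. Then $1-\Gamma>0$, and $\Gamma$ is smooth up to $s=0$, with $\Gamma(0)=0$.

The equations are the first two equations of (3.2), with the pressure term replaced by $\frac{(1+s)\theta}s\gamma(1-\Gamma)\nabla q$. The model system is (1.3). Use the same $(\bar q,\bar u)$ as before, put $\bar\theta=\bar s^{1-\gamma}$, and set

$$
\Phi=\Big(\sqrt\gamma\,(q-\bar q),\ \frac{u-\bar u}{\sqrt{\bar\theta}}\Big),\qquad
\mathbb A(e)\Phi=(e\cdot\Phi_2,\ \Phi_1e),\qquad
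\Sigma=\operatorname{diag}\big(1-\Gamma,\ (\bar\theta/\theta)I_2\big).
$$

The proof of Lemma 8 applies with $\omega=0$ and without the third component. Sections 4 and 5 use only Proposition 3, Lemma 8, (3.6), and the symmetric divergence–gradient form of $\mathbb A$. They therefore apply unchanged. ∎
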